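\documentclass[a4paper,10pt,twoside]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage[bookmarks]{hyperref}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\scal}[1]{\left\langle #1 \right\rangle}

\begin{document}
\title{\sc Strichartz estimates beyond the Ehrenfest time for almost every metric on a compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

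\begin{abstract}
We show that the loss of derivatives in the Strichartz estimates of Burq--G\'erard--Tzvetkov and Dinh is not optimal for typical metrics. The metric is drawn from a Gaussian measure on an arbitrary conformal class and has any prescribed large finite regularity. On every compact manifold we gain a power of the frequency for all non-sharp admissible pairs with $2<p<\infty$. In negative curvature we gain a power for the sharp pairs as well, where only logarithmic gains were known. As an application, for almost every metric on any compact three-manifold, the defocusing Schr\"odinger equation is globally well-posed in the energy space for a range of powers above the cubic one.
\end{abstract}

\section{Introduction and main results}

We study the fractional Schr\"odinger equation
\[
i\partial_t u+\Lambda_g^\sigma u=0,\qquad u(0)=u_0,
\]
where $\sigma>1$, $\Lambda_g=\sqrt{-\Delta_g}$, and $(M,g)$ is a compact connected Riemannian manifold without boundary of dimension $d\geq2$. We call a pair $(p,q)$ \emph{admissible} if
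\[
p\in[2,\infty],\qquad q\in[2,\infty),\qquad \frac2p+\frac dq\leq\frac d2,
\]
and \emph{sharp} if the last inequality is an equality. Put $\gamma_{pq}=\frac d2-\frac dq-\frac\sigma p$. The question is for which $\gamma$ one has, on a bounded interval $I$,
\begin{equation}\label{str}
\|e^{it\Lambda_g^\sigma}u_0\|_{L^p(I,L^q(M))}\leq C\|u_0\|_{H^\gamma(M)} .
\end{equation}
On Euclidean space one can take $\gamma=\gamma_{pq}$. On a compact manifold, \eqref{str} holds with
\begin{equation}\label{loss}
\gamma=\gamma_{pq}+\frac{\sigma-1}{p}.
\end{equation}
This is due to Burq--G\'erard--Tzvetkov \cite{BGT} for $\sigma=2$ (see also \cite{ST}) and to Dinh \cite{Dinh} in general. At frequency $1/h$, they prove the Euclidean estimate on intervals of length $h^{\sigma-1}$ and add up these intervals. Thus \eqref{loss} allows a wave to refocus each time it has travelled a unit distance.

The exponent \eqref{loss} is optimal on the sphere at the endpoint $p=2$, $d\geq3$. Smaller exponents are known when the spectrum is explicit or nearly so, for instance on tori \cite{Bourgain,BD} and on spheres and Zoll manifolds \cite{BGT,HSZoll}. In negative curvature one expects waves to disperse well, but the known gains are logarithmic. For $\sigma=2$, Blair--Huang--Sogge \cite{BHS} and Huang--Sogge \cite{HS} proved the Euclidean estimate on intervals of length $h\log(1/h)$; see \cite{HQ} for inhomogeneous estimates. This length corresponds to the Ehrenfest time, at which their parametrix has too many terms to be summed.

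In this paper we pass the Ehrenfest time by a power of $h$, for almost every metric. Fix any smooth metric $g_0$ on $M$, and let $(e_j)$ be a real orthonormal basis with $-\Delta_{g_0}e_j=\lambda_j^2e_j$. Let $(\omega_j)$ be independent standard Gaussian variables and set
\begin{equation}\label{random}
g=e^{2f}g_0,\qquad f=\sum_j(1+\lambda_j^2)^{-s/2}\,\omega_je_j .
\end{equation}
Throughout, $s\geq s_0(d)$ is fixed, where $s_0(d)$ is a large constant. For every integer $m<s-d/2$, the metric $g$ is almost surely of class $C^m$, and it lies with positive probability in any given $C^m$ neighborhood of $g_0$.

\begin{theorem}\label{thm1}
Let $\sigma>1$ and let $g$ be given by \eqref{random}. Almost surely, for every non-sharp admissible pair with $2<p<\infty$, the estimate \eqref{str} holds with
\[
\gamma=\gamma_{pq}+\frac{(\sigma-1-\delta)_+}{p},
\]
where $\delta>0$ depends only on $d,s,p,q$. In particular there is no loss when $1<\sigma\leq1+\delta$.
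\end{theorem}

No assumption is made here on the geodesic flow. For sharp pairs, the Euclidean estimate is also saturated by wave packets which follow a single geodesic. We treat them when the curvature is negative.

\begin{theorem}\label{thm2}
Let $\sigma>1$ and let $g$ be given by \eqref{random}. Almost surely on the event that $g$ has negative sectional curvature, for every admissible pair with $2<p<\infty$ there is $\delta>0$ such that \eqref{str} holds with
\[
\gamma=\gamma_{pq}+\frac{\sigma-1}{p}-\delta .
\]
\end{theorem}

\begin{rem}
\begin{itemize}
\item[1.] For example, for almost every negatively curved metric on a surface there is $\gamma<1/4$ such that $\|e^{it\Delta_g}u_0\|_{L^4(I\times M)}\leq C\|u_0\|_{H^\gamma}$.
\item[2.] The gain $\delta$ is small and tends to zero as $s\to\infty$. In Theorem \ref{thm2} it also depends on $\sigma$ and $g$. We obtain no power gain for $C^\infty$ metrics, for a prescribed metric such as a hyperbolic one, or at the endpoint $p=2$.
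\item[3.] The closest earlier use of randomness that we know is by Ingremeau--Vogel \cite{IV}. They improve $L^\infty$ bounds for eigenfunctions by a power, in negative curvature, after adding to the Laplacian a random pseudo-differential perturbation depending on $h$. Canzani--Galkowski \cite{CG} obtain logarithmic gains in the Weyl law for typical metrics of finite regularity. Strichartz estimates on generic flat tori are studied in \cite{DGG}.
\end{itemize}
\end{rem}

Let us describe the proof. We must show that a concentrated state $u$ does not evolve into another concentrated state $u'$. We cut $M$ into cells of size $r=h^\beta$ and change $f$ slightly and independently on each cell. This hardly affects the law of $f$, but it gives a random phase to every wave crossing the cell. The part of the transition amplitude that crosses a given cell is holomorphic in the corresponding variable, and it is absorbed when that variable becomes complex. Hence its conditional mean is negligible, however long the evolution lasts. Complex shifts of this kind go back to Lloyd \cite{Lloyd}. A concentration inequality in the spirit of Stein's method \cite{Chatterjee} then shows that only waves confined to a few thin tubes can contribute. No parametrix is needed for long times.

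A wave emitted from a point puts little mass in a few tubes, and this gives Theorem \ref{thm1}. In negative curvature no wave can stay in a few tubes, by a variant of the hyperbolic dispersion estimate of Anantharaman and Nonnenmacher \cite{A,AN}. For Theorem \ref{thm2} we must also treat all concentrated states at once. We show by Maurey's empirical method (see \cite{Carl}) that they form a set of small metric entropy.

We next give applications to nonlinear equations. Consider first, in dimension three,
\begin{equation}\tag{NLS}
i\partial_tu+\Delta_gu=|u|^{\nu-1}u,\qquad u(0)=u_0\in H^1(M).
\end{equation}
On a general compact three-manifold, the global theory of \cite{BGT} stops exactly at $\nu=3$. To our knowledge, larger powers have been treated only in special geometries, such as $\mathbb T^3$, $\mathbb S^3$, $\mathbb S^2\times\mathbb S^1$ and Zoll manifolds \cite{Bourgain,BGT2,Herr}.

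\begin{theorem}\label{thm3}
Let $d=3$ and let $g$ be given by \eqref{random}. There is $\nu_0>3$, depending only on $s$, such that almost surely the following holds for all $3\leq\nu<\nu_0$. For every $u_0\in H^1(M)$, \emph{(NLS)} has a global solution $u\in C(\R,H^1(M))$. It is unique in the Bourgain space $X^{1,b}_{\rm loc}$ for some $b>1/2$. For every $T$, the map $u_0\mapsto u\in C([-T,T],H^1)$ is Lipschitz on bounded sets.
\end{theorem}

Consider next
\begin{equation}\tag{NLFS}
i\partial_tu+\Lambda_g^\sigma u=\pm|u|^{\nu-1}u .
\end{equation}
The local theory in \cite{BGT,Dinh} requires $\gamma>d/2-1/(\nu-1)$ when $\nu\geq3$. This threshold is also not the typical one.

\begin{theorem}\label{thm4}
Let $\sigma>1$ and let $g$ be given by \eqref{random}. There is $\delta=\delta(d,s,\sigma)>0$ such that almost surely, for every odd integer $\nu\geq5$, \emph{(NLFS)} is locally well-posed in $H^\gamma(M)$ whenever $\frac d2-\frac{1+\delta}{\nu-1}<\gamma\leq d$.
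\end{theorem}

Section 2 contains the probabilistic argument and the proof of Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Section 3, and the nonlinear results in Section 4. Two auxiliary lemmas are left to the appendix.

\textbf{Notation.} We write $A\lesssim B$ for $A\leq CB$ with $C$ independent of $h$. The parameter $h$ is dyadic and sufficiently small, and $K=\log^2(1/h)$. Norms without subscript are $L^2$ norms or operator norms on $L^2$.

\section{Strichartz estimates on compact manifolds}

\subsection{Notations}

We work on the fixed space $L^2(M,d\mathrm{vol}_{g_0})$, with the self-adjoint operator
\[
P=P_f=e^{df/2}(-\Delta_g)e^{-df/2}=-\mathrm{div}_{g_0}(e^{-2f}\nabla_{g_0})+w_f .
\]
Here $w_f$ is a smooth function of the $2$-jet of $f$. The conjugation changes $L^q$ norms by bounded factors.

Let $k=k(d)$ be a large integer and $s_0=k+d$. Put $\Omega_R=\{\|f\|_{C^k}\leq R\}$, and let $\Omega_R^-$ be the set of $f\in\Omega_R$ for which the sectional curvature of $g$ is at most $-1/R$. It suffices to prove Theorems \ref{thm1} and \ref{thm2} almost surely on $\Omega_R$ and $\Omega_R^-$ respectively, for each integer $R$. We fix $R$. Constants may depend on $R$ and are uniform for $f\in\Omega_{3R}$.

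Let $\varphi\in C_0^\infty((1/4,4))$ be a real Littlewood--Paley cutoff. Let $\tilde\varphi\in C_0^\infty((1/8,8))$ take values in $[0,1]$ and equal $1$ on $[1/4,4]$. Choose a real $\psi\in C_0^\infty((0,\infty))$ with $\psi(\lambda)^2=\sigma\lambda^{\sigma/2}$ on $[1/8,8]$. Define $\Theta$ by $2\lambda\Theta'(\lambda)=\psi(\lambda)^2$ and $\Theta(1)=1$, and set
\[
A=A_f=h^{-1}\Theta(h^2P),\qquad U(t)=e^{-itA}.
\]
Then $U(t)\varphi(h^2P)=e^{-ith^{\sigma-1}P^{\sigma/2}}\varphi(h^2P)$. The sign in the exponent does not affect \eqref{str}. Let $\Phi^t$ be the Hamiltonian flow of $\Theta(|\xi|_g^2)$. On $\Ec=\{1/8\leq|\xi|_g^2\leq8\}$ it follows the geodesics of $g$, with speed $\sigma|\xi|_g^{\sigma-1}$.

For a function $Q$ on $M$ we put
\[
Q^\sharp=\psi(h^2P)\,Q\,\psi(h^2P),\qquad U_Q(t)=e^{-it(A+Q^\sharp)} .
\]
The generator is bounded. The operator $U_Q(t)$ is unitary if $Q$ is real, and it is a contraction if $\mathrm{Im}\,Q\leq0$ and $t\geq0$.

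\subsection{Functional calculus}

The facts in this subsection are usually stated for smooth metrics. Each uses an expansion to an order depending only on $d$, so its constants involve only finitely many derivatives of the metric. We take $k$ larger than this number. The estimates then hold uniformly on $\Omega_{3R}$, by approximation.

Let $J=[0,t_0]$, and let $S=S_f$ be the operator $u\mapsto(U(t)\varphi(h^2P)u)_{t\in J}$. Put $\kappa=\frac d2-\frac dq-\frac1p$. The following is contained in \cite[Sections 2 and 3]{Dinh}; see also \cite[Section 2]{BGT}.

\begin{prop}\label{known}
If $t_0>0$ is small, then
\begin{align}
\|U(t)\varphi^2(h^2P)\|_{L^1\to L^\infty}&\lesssim h^{-d}(1+|t|/h)^{-d/2},\qquad |t|\leq t_0,\label{disp}\\
\|S\|_{L^2\to L^p(J,L^q)}&\lesssim h^{-\kappa}.\label{short}
\end{align}
Here $(p,q)$ is admissible, or $p>2$ and $q=\infty$. For $2\leq q<\infty$ one has $\|u\|_{L^q}^2\lesssim\|u\|^2+\sum_h\|\varphi(h^2P)u\|_{L^q}^2$.
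\end{prop}

We also use two consequences of the pseudo-differential expansion of $\chi(h^2P)$, $\chi\in C_0^\infty(\R)$, given in these papers. First, $\chi(h^2P)$ and $h\nabla\chi(h^2P)$ map $L^a$ to $L^b$ with norm $O(h^{d/b-d/a})$ for $a\leq b$ (Bernstein's inequalities). Second, in local coordinates,
\begin{equation}\label{point}
u_x:=h^{d/2}\varphi(h^2P)\delta_x=h^{-d/2}\phi_x\big((\cdot-x)/h\big)+O_{L^2}(h),
\end{equation}
where $\phi_x$ lies in a bounded set of Schwartz functions and depends on $f$ only through $f(x)$.

We quantize symbols by the anti-Wick rule in charts, using a quadratic partition of unity. Thus every $u\in L^2$ has a positive measure $\mu_u$ on $T^*M$ of mass at most $\|u\|^2$, given by the squared modulus of its FBI transforms, and
\begin{equation}\label{wick}
\scal{\Op(a)u,u}=\int a\,d\mu_u,\qquad\|\Op(a)u\|^2\leq\int|a|^2\,d\mu_u .
\end{equation}
All symbols are supported in a fixed compact subset of $T^*M$.

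Let $r=h^\beta$, where $\beta>0$ is small. A symbol, function or vector field is called \emph{tame} if its $C^{k_1}$ norm is $O(r^{-C})$. Here $k_1=k_1(d)$ is large and $k\geq k_1+10$. For operators, vectors or numbers, we write $X\approx Y$ if $X-Y$ has norm $O(hr^{-C})$. \emph{The exponents $C$ never depend on $\beta$.} They depend only on $d$ as long as the flow is used only for bounded times. We take $\beta$ so small that all these errors are at most $h^{1/2}$.

\begin{prop}\label{calc}
Let the symbols $a,b$, the functions $W,Q$ and the vector field $X$ be tame, with $W$ real and $\mathrm{Im}\,Q\leq0$. Let $0\leq t\leq C\log(1/r)$ and $\chi\in C_0^\infty(\R)$.
\begin{itemize}
\item[(i)] $\Op(a)\Op(b)\approx\Op(ab)$, $\ \chi(h^2P)\approx\Op(\chi(|\xi|^2_g))$, $\ Q\,\Op(a)\approx\Op(Qa)$, and $-ihX\Op(a)\approx\Op(\xi(X)a)$.
\item[(ii)] $A_{f-hW}\approx A_f+W^\sharp$.
\item[(iii)] $\Op(b)U(t)\approx U(t)\Op(b\circ\Phi^t)$ and $U_Q(t)\tilde\varphi(h^2P)\approx U(t)\Op(m_t^Q)$, where
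\[
m^Q_t=\tilde\varphi(|\xi|_g^2)\exp\Big(-i\psi(|\xi|_g^2)^2\int_0^tQ\circ\Phi^{t'}dt'\Big).
\]
\end{itemize}
\end{prop}

\begin{proof}
Part (i) is the symbolic calculus at principal level \cite{Zworski}. For (ii), write
\[
h^2P_{f-hW}=h^2P+2hW\,h^2P+h^2B,
\]
where $B$ is a semi-classical differential operator of order two with coefficients $O(r^{-C})$. On $[0,\infty)$, $\Theta$ is a constant plus a compactly supported function. We insert the resolvent identity in the Helffer--Sj\"ostrand formula and commute $W$ with the resolvent. This gives $A_{f-hW}-A_f\approx2Wh^2P\,\Theta'(h^2P)=W\psi(h^2P)^2\approx W^\sharp$.

The first formula in (iii) is Egorov's theorem; note that $b\circ\Phi^t$ is tame, since the derivatives of $\Phi^t$ are $O(e^{Ct})$. Together with (i), it shows that $(i\partial_t-A-Q^\sharp)U(t)\Op(m^Q_t)\approx0$. The second formula follows from Duhamel's formula, because $U_Q$ is a contraction.
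\end{proof}

A vector $u$ of norm $O(1)$ is called \emph{localized} if $u\approx\tilde\varphi(h^2P)u$. Since $[\tilde\varphi(h^2P),Q^\sharp]\approx0$, this property is preserved by $U_Q(t)$ for $0\leq t\leq1/r$, and for $|t|\leq1/r$ if $Q$ is real.

\subsection{Reduction of problem}

Put $\Kc_t=SU(t)S^*$. By \eqref{short}, it maps $L^{p'}(J,L^{q'})$ to $L^p(J,L^q)$ with norm $O(h^{-2\kappa})$ for all $t$. Any power gain over this bound improves the Strichartz estimate.

\begin{prop}\label{reduc}
Let $\delta>0$ and $T_0=T_0(h)\geq1$. Suppose that
\begin{equation}\label{noreturn}
\|\Kc_t\|_{L^{p'}L^{q'}\to L^pL^q}\lesssim h^{-2\kappa+\delta}\qquad\text{for }t\in t_0\Z,\quad T_0\leq t\leq h^{-\delta}.
\end{equation}
Then
\[
\|e^{itP^{\sigma/2}}\varphi(h^2P)u_0\|_{L^p(I,L^q)}\lesssim T_0^{1/2}h^{-\gamma_{pq}-(\sigma-1-\delta)_+/p}\|u_0\| .
\]
\end{prop}

\begin{proof}
Cover $[0,h^{-\delta}]$ by the intervals $jt_0+J$. The $TT^*$ operator on this interval has blocks $\Kc_{(i-j)t_0}$, and $\Kc_{-t}=\Kc_t^*$. By Young's inequality its norm is at most the sum of the norms of the $\Kc_{jt_0}$ with $|jt_0|\leq h^{-\delta}$, which is $O(T_0h^{-2\kappa})$. We have $\kappa=\gamma_{pq}+(\sigma-1)/p$. So, after rescaling time, we obtain the bound $T_0^{1/2}h^{-\gamma_{pq}}$ on every interval of length $h^{\sigma-1-\delta}$. Finally, $I$ is covered by $O(h^{-(\sigma-1-\delta)_+})$ such intervals.
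\end{proof}

\subsection{The random phase argument}

Fix $\ell>0$, small compared with the injectivity radius, the curvature scale and the speeds on $\Ec$. An \emph{arc} is an oriented $g$-geodesic segment of length $\ell$. Fix $\rho_0\ll\ell$, and take $t_0$ so small that trajectories in $\Ec$ move by less than $\rho_0/10$ in time $t_0$. In this subsection, balls refer to $g_0$.

Let $(x_b)$ be a maximal $r$-separated subset of $M$. We call $B_b=B(x_b,4r)$ a \emph{cell}. Let $(\chi_b)$ be a nonnegative partition of unity with $\mathrm{supp}\,\chi_b\subset B(x_b,2r)$. Let $V_b\in C_0^\infty(B_b)$ take values in $[0,1]$ and equal $1$ on $B(x_b,3r)$. The derivatives of order $j$ of these functions are $O(r^{-j})$.

Given two balls $D,D'$ of radius $\rho_0$, let $\Bc$ be the set of cells disjoint from $D\cup D'$. With independent standard Gaussian variables $\theta=(\theta_b)_{b\in\Bc}$, set
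\[
W_\theta=\frac Kr\sum_{b\in\Bc}\theta_bV_b .
\]
We call $\theta$ \emph{moderate} if $\max|\theta_b|\leq1/r$. This fails with probability at most $e^{-c/r^2}$. For moderate $\theta$ the function $W_\theta$ is tame, and $\|hW_\theta\|_{H^s}\leq h^{1/2}$ if $\beta$ is small in terms of $s$. By Proposition \ref{calc}(ii),
\begin{equation}\label{model}
e^{-itA_{f-hW_\theta}}\approx U_{W_\theta}(t),\qquad|t|\leq1/r .
\end{equation}
The next lemma allows us to fix $f$ and use only the randomness of $\theta$.

\begin{lem}\label{transfer}
Let $E\subset\Omega_R$ be a Borel set. Suppose that, for every $f\in\Omega_{2R}$,
\[
\Pb_\theta(\theta\text{ is moderate and }f-hW_\theta\in E)\leq\epsilon .
\]
Then $\Pb(f\in E)\lesssim\epsilon^{1/2}$. The same holds with $\Omega^-_R,\Omega^-_{2R}$ in place of $\Omega_R,\Omega_{2R}$.
\end{lem}

\begin{proof}
The Cameron--Martin space of \eqref{random} is $H^s$. For $\|v\|_{H^s}\leq1$, the Cameron--Martin formula \cite{Bog} and the Cauchy--Schwarz inequality give $\Pb(f\in E)^2\leq e\,\Pb(f-v\in E)$. Take $v=hW_\theta$ and integrate over moderate $\theta$. Since $\|v\|_{C^k}\lesssim h^{1/2}$, the condition $f-v\in E$ forces $f\in\Omega_{2R}$, respectively $f\in\Omega_{2R}^-$. We conclude by Fubini's theorem.
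\end{proof}

Let $Y$ be a set of cells. An arc is \emph{$Y$-rich} if at least half of its length lies in the cells of $Y$. Let $Y^*$ consist of $Y$ and of all cells which meet a $Y$-rich arc.

\begin{lem}\label{rich}
Let $\#Y\leq N/r$ with $N\geq1$. There are $O(N^2)$ geodesic segments of length $3\ell$ such that every $Y$-rich arc lies within $O(r)$ of one of them in $S^*M$. In particular $\#Y^*\lesssim N^2/r$.
\end{lem}

\begin{proof}
To a rich arc, associate the ordered pairs of cells of $Y$ that it visits at two points, the second at least $\ell/10$ after the first. The pairs of points concerned have measure $\gtrsim1$, and a pair of cells accounts for measure $O(r^2)$. So there are $\gtrsim r^{-2}$ associated pairs. Take a maximal family of rich arcs whose sets of pairs are disjoint. It has $O(N^2)$ members, and every rich arc shares a pair with one of them. A short geodesic depends in a Lipschitz way on two of its points at distance at least $\ell/10$. It therefore suffices to extend each member by $\ell$ at both ends.
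\end{proof}

The following proposition is the main step of the paper. The \emph{initial arc} of $(x,\xi)$ is the arc leaving $x$ in the direction $\xi$.

\begin{prop}\label{main}
Fix $n\geq1$ and $0<\beta'\leq1/8$, and put $\eta=r^{\beta'}$. Let $1\leq\tau\leq\log(1/r)$ and $n\tau+1\leq t\leq\eta^{-1/10}$. Let $f\in\Omega_{2R}$, and let $u,u'$ be localized vectors of norm at most $1$, independent of $\theta$. Outside an event of $\theta$-probability at most $\exp(-\eta^{-1/10})$,
\begin{equation}\label{confine}
|\scal{U_{W_\theta}(t)u,u'}|\leq\|U(\tau)\Op(a_{n-1})\cdots U(\tau)\Op(a_0)u\|+2n\eta^{1/10}.
\end{equation}
Here the $a_j$ are tame symbols supported in $\Ec$, depending on $\theta$, with $|a_j|\leq1$. For each $j$ there is a set $Y_j$ of at most $\eta^{-2\cdot3^j}/r$ cells such that $|a_j|\leq h$ at every point whose initial arc is not $Y_j$-rich.
\end{prop}

\begin{proof}
We reveal the variables $\theta_b$ in $n$ stages. At stage $j$ we have revealed those in a set $Z_j\subset\Bc$, and we have a localized vector $u_j$, of norm at most $1$, determined by them. We start from $Z_0=\emptyset$ and $u_0=u$. The set $Z_{j+1}$ will be determined by the variables in $Z_j$. Hence, conditionally on what has been revealed, the other variables remain independent standard Gaussians. We discard the event that a revealed variable exceeds $1/r$ in modulus.

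\paragraph{Step 1: Decomposition of the amplitude.}
Let $Y_j$ consist of $Z_j$ and of the cells $b\in\Bc$ such that
\begin{equation}\label{heavy}
\int_0^\tau\!\!\int_{\Ec}\chi_b\circ\Phi^{t'}\,d\mu_{u_j}\,dt'>\eta r .
\end{equation}
At most $\tau/(\eta r)$ cells satisfy \eqref{heavy}. Put
\[
Q=W_\theta-iK\sum_{b\in\Bc\setminus Y_j}\chi_b,\qquad T=t-j\tau,
\]
and define
\[
F=\scal{U_{W_\theta}(T)u_j,u'}-\scal{U_{W_\theta}(T-\tau)U_Q(\tau)u_j,u'} .
\]
By Duhamel's formula, $F=\sum_{b\in\Bc\setminus Y_j}F_b$, where
\[
F_b=K\int_0^\tau\scal{U_{W_\theta}(T-t')\chi_b^\sharp U_Q(t')u_j,u'}dt' .
\]
For all real $\theta$ we have $|F|\leq2$ and $|F_b|\lesssim K^2$. We claim that $|F|\leq\eta^{1/10}$ with high conditional probability.

\paragraph{Step 2: Size of the terms and of the gradient.}
Let $\theta$ be moderate and $b\in\Bc\setminus Y_j$. By Proposition \ref{calc}(iii), the bound $|m^Q_{t'}|\leq1$ and the failure of \eqref{heavy},
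\[
\int_0^\tau\scal{\chi_b^\sharp U_Q(t')u_j,U_Q(t')u_j}dt'\lesssim\eta r .
\]
The vector $v=U_{W_\theta}(-T)u'$ is localized, and a trajectory in $\Ec$ spends a time $O(r)$ in a given cell during each unit of time. So, in the same way,
\[
\int_0^\tau\scal{\chi_b^\sharp U_{W_\theta}(t')v,U_{W_\theta}(t')v}dt'\lesssim\tau r .
\]
Since $\chi_b^\sharp\geq0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{size}
|F_b|\lesssim K^2\eta^{1/2}r .
\end{equation}
Next, the derivative in $\theta_b$ of each of the two terms of $F$ has the form
\[
-\frac{iK}r\int_0^T\scal{V_b^\sharp v_1(t'),v_2(t')}dt',
\]
where $v_1,v_2$ have norm at most $1$ and are the same for all $b$. The cells have bounded overlap. Therefore, for all real $\theta$,
\begin{equation}\label{grad}
\sum_b|\partial_{\theta_b}F|\lesssim Kt/r .
\end{equation}

\paragraph{Step 3: Conditional means.}
Let $\E_b$ denote integration in $\theta_b$ alone. Both propagators in $F_b$ run forward in time, and $V_b^\sharp\geq0$. Hence $F_b$ is an entire function of $\theta_b$ which is bounded for $\mathrm{Im}\,\theta_b\leq0$. Moving the contour in the Gaussian integral, we get
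\[
|\E_bF_b|\leq e^{1/2}\,\E_b|F_b(\theta_b-i)| .
\]
This shift replaces $W_\theta$ by $Q'=W_\theta-i(K/r)V_b$. A trajectory in $\Ec$ which starts in $\mathrm{supp}\,\chi_b$ stays in $\{V_b=1\}$ for a time $\gtrsim r$. Thus $|\chi_bm_1^{Q'}|\leq e^{-cK}\leq h$. By Proposition \ref{calc}, $U_{Q'}(1)\chi_b^\sharp w\approx0$ for every localized $w$ when $\theta$ is moderate. Since $T-t'\geq1$ and the remaining evolution is a contraction, $F_b(\theta_b-i)\approx0$. The range $|\theta_b|>1/r$ contributes $O(h)$ to the integral. So, for moderate $\theta$,
\begin{equation}\label{mean}
\sum_b|\E_bF_b|\leq h^{1/2}.
\end{equation}

We now apply Lemma \ref{stein} to the unrevealed variables, with $m=\lceil\eta^{-1/10}\rceil$ and $F_b=0$ for $b\in Y_j$. By \eqref{size}, \eqref{grad} and \eqref{mean},
\[
\|F\|_{L^{2m}}^2\lesssim mK^3t\eta^{1/2}+h^{1/2}\lesssim K^3\eta^{3/10}.
\]
By Markov's inequality, $|F|\leq\eta^{1/10}$ outside an event of conditional probability at most $e^{-2m}$.

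\paragraph{Step 4: The next stage.}
Put $Z_{j+1}=Y_j^*\cap\Bc$. Let $Q_j$ be obtained from $Q$ by setting $\theta_b=0$ for $b\notin Z_{j+1}$, and let
\[
u_{j+1}=U_{Q_j}(\tau)u_j,\qquad a_j=m_\tau^{Q_j}.
\]
Consider a trajectory in $\Ec$ of duration $\tau$. Suppose it contains an arc which is not $Y_j$-rich. Then a length $\ell/4$ of this arc avoids the cells of $Y_j$ and those which meet $D\cup D'$. On this part, $\sum_{\Bc\setminus Y_j}\chi_b=1$. So $|m_\tau^Q|$ and $|a_j|$ are at most $e^{-cK}\leq h$ at the starting point. Otherwise the trajectory meets only cells of $Y_j^*$, and $m_\tau^Q=a_j$ at the starting point. By \eqref{wick} and Proposition \ref{calc}(iii), for moderate $\theta$,
\[
U_Q(\tau)u_j\approx u_{j+1}\approx U(\tau)\Op(a_j)u_j .
\]
Lemma \ref{rich} gives $r\#Y_{j+1}\lesssim(1+r\#Y_j)^2+\tau/\eta$, and the bound on $\#Y_j$ follows by induction. Adding the $n$ estimates on $F$ gives \eqref{confine}. The total exceptional probability is at most $ne^{-2m}+e^{-c/r^2}\leq e^{-m}$.
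\end{proof}

\subsection{Dispersive estimates}

\begin{prop}\label{longdisp}
There is $\delta_0=\delta_0(d,s)>0$ such that almost surely, for all small dyadic $h$,
\[
\|U(t)\varphi^2(h^2P)\|_{L^1\to L^\infty}\leq h^{-d+\delta_0},\qquad2\leq t\leq2h^{-\delta_0}.
\]
\end{prop}

\begin{proof}
The kernel of this operator is $h^{-d}\scal{U(t)u_x,u_y}$, with $u_x$ as in \eqref{point}. Take $n=\tau=1$ and $\eta=r^{1/8}$. The flow is used only for bounded times, so $\beta$ depends only on $d$ and $s$. Fix $x,y$ and $2\leq t\leq\eta^{-1/10}$, and center $D,D'$ at $x,y$.

Let $f\in\Omega_{2R}$ and apply Proposition \ref{main} to fixed multiples of $u_x,u_y$. Consider the points above $B(x,r)$ whose initial arc is $Y_0$-rich. By Lemma \ref{rich}, their directions lie in $O(\eta^{-4})$ caps of radius $O(r)$. The FBI transform of the main term in \eqref{point} has squared modulus $O(h^{-d/2}(1+|z-x|/\sqrt h)^{-N})$ at $(z,\xi)$, for every $N$. Hence \eqref{wick} gives
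\[
\|\Op(a_0)u_x\|^2\lesssim\eta^{-4}r^{d-1}+h\lesssim r^{1/2}.
\]
So $|\scal{U_{W_\theta}(t)u_x,u_y}|\lesssim\eta^{1/10}$ outside an event of probability $\exp(-\eta^{-1/10})$.

By \eqref{point}, replacing $f$ by $f-hW_\theta$ changes $u_x$ and $u_y$ by $O(h)$. Using \eqref{model} and Lemma \ref{transfer}, we obtain
\[
\Pb\big(f\in\Omega_R,\ |\scal{U(t)u_x,u_y}|>\eta^{1/20}\big)\lesssim\exp(-\tfrac12\eta^{-1/10}).
\]
The function $\scal{U(t)u_x,u_y}$ is Lipschitz in $(t,x,y)$ with constant $O(1/h)$, by Bernstein's inequalities. It therefore suffices to control it on a grid of $O(h^{-C})$ points. The resulting probabilities are summable over dyadic $h$. The Borel--Cantelli lemma gives the result with $\delta_0=\beta/200$.
\end{proof}

\paragraph{Proof of Theorem \ref{thm1}.}
Proposition \ref{longdisp} gives \eqref{noreturn} for $p=q=\infty$, with $T_0=3$ and $\delta=\delta_0$. If $(p,q)$ is non-sharp and $2<p<\infty$, then $(\vartheta p,\vartheta q)$ is admissible for some $\vartheta<1$. For that pair we have the bound without gain, by \eqref{short}. Since $\kappa$ is affine in $(1/p,1/q)$, interpolation gives \eqref{noreturn} for $(p,q)$ with $\delta=(1-\vartheta)\delta_0$. We conclude by Proposition \ref{reduc} and the Littlewood--Paley inequality. The finitely many remaining values of $h$ are handled by Bernstein's inequalities. \hfill$\Box$

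\section{Strichartz estimates in negative curvature}

In this section $p=q=2(d+2)/d$ unless stated otherwise, so that $\kappa=1/p$.

\subsection{The entropy of concentrated states}

\begin{lem}\label{entropy}
There is $C_*=C_*(d)$ with the following property. Let $f\in\Omega_{2R}$ and $h\leq\epsilon\leq1/K$. Every subset of
\[
\{h^{1/p}S^*G:\ \|G\|_{L^{p'}(J\times M)}\leq1\}
\]
contains an $\epsilon$-net for the $L^2$ norm with at most $\exp(\epsilon^{-C_*})$ elements.
\end{lem}

\begin{proof}
For $G,G'$ in the unit ball,
\[
\|S^*(G-G')\|^2=\scal{\Kc_0(G-G'),G-G'}\leq2\|\Kc_0(G-G')\|_{L^p}.
\]
So it suffices to split the ball into $\exp(\epsilon^{-C_*})$ classes, within each of which the right side is at most $\epsilon^2h^{-2/p}$.

Use a smooth partition of unity in the difference of the two time variables to write $\Kc_0=\sum_\lambda\Kc^\lambda$. Here $\lambda\in[h,1]$ is dyadic, and the time difference is of size $\lambda$, or $O(h)$ when $\lambda=h$. By \eqref{disp} and unitarity,
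\[
\|\Kc^\lambda\|_{L^1\to L^\infty}\lesssim(h\lambda)^{-d/2},\qquad\|\Kc^\lambda\|_{L^2\to L^2}\lesssim\lambda .
\]
The kernel $k_\lambda(z,z')$ of $\Kc^\lambda$ is Lipschitz with constant $O(h^{-C})$.

For dyadic $\alpha$, let $G_\alpha$ be the part of $G$ where $\alpha\leq|G|<2\alpha$. Then
\[
\|G_\alpha\|_{L^1}\leq\alpha^{1-p'},\qquad\|G_\alpha\|_{L^2}^2\lesssim\alpha^{2-p'}.
\]
If $C$ is large, the levels outside $[h^C,h^{-C}]$ have total $L^1$ norm $O(h^{d+3})$ and may be ignored. This leaves $O(K)$ pairs $(\lambda,\alpha)$.

Fix such a pair, and let $\epsilon_1=\epsilon^{2(d+2)}$. Choose $m=\lceil C\epsilon_1^{-2}\log(1/h)\rceil$ independent points $z_i$ with density proportional to $|G_\alpha|$. By Hoeffding's inequality on a grid of mesh $h^C$, with positive probability,
\[
\sup_z\Big|\Kc^\lambda G_\alpha(z)-\frac{\|G_\alpha\|_{L^1}}m\sum_{i=1}^m\frac{G(z_i)}{|G(z_i)|}k_\lambda(z,z_i)\Big|\lesssim\epsilon_1(h\lambda)^{-d/2}\alpha^{1-p'}.
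\]
The estimate persists if the points $z_i$, the phases and the number $\alpha^{p'-1}\|G_\alpha\|_{L^1}$ are rounded to grids of mesh $h^C$. There are at most $h^{-Cm}$ rounded sums.

Put $G$ and $G'$ in the same class if they have been assigned the same rounded sum for every $(\lambda,\alpha)$. There are at most $\exp(CK^2\epsilon_1^{-2})$ classes. Within a class, H\"older's inequality between $L^\infty$ and $L^2$ gives
\[
\|\Kc^\lambda(G_\alpha-G'_\alpha)\|_{L^p}\lesssim\big(\epsilon_1(h\lambda)^{-d/2}\alpha^{1-p'}\big)^{1-2/p}\big(\lambda\alpha^{1-p'/2}\big)^{2/p}=\epsilon^4h^{-2/p}.
\]
We sum over the $O(K)$ pairs and use $K\leq1/\epsilon$.
\end{proof}

\subsection{Hyperbolic dispersion}

A \emph{box} is a set of points $(x,\xi)\in\Ec$ for which $(x,\xi/|\xi|_g)$ lies within $O(r)$ of a given geodesic segment of length $3\ell$, and $|\xi|_g$ lies in a given interval of length $O(1/K)$. The next lemma is a weak form of the estimate in \cite{A,AN}. We prove it directly, since our metrics have finite regularity and our cutoffs depend on $h$.

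\begin{lem}\label{hyp}
There is $c_1\in(0,1]$ such that, for all small $\beta$, there is an integer $n$ with the following property. Let $f\in\Omega_{2R}^-$ and $\tau=c_1\log(1/r)$. Let $a_0,\dots,a_{n-1}$ be tame symbols, with a fixed exponent, such that $|a_j|\leq1$ and $a_j$ is supported in a box $\Xc_j$. Then
\[
\|U(\tau)\Op(a_{n-1})\cdots U(\tau)\Op(a_0)\|\lesssim r .
\]
\end{lem}

\begin{proof}
For a unit vector $u$, put $v_0=\Op(a_0)u$ and $v_{j+1}=\Op(a_{j+1})U(\tau)v_j$. We first show that $v_j$ becomes smooth along expanding spheres. We then show that such a function cannot stay in the boxes.

\paragraph{Step 1: Lifting the boxes.}
We may assume that $\Phi^\tau(\Xc_j)$ meets $\Xc_{j+1}$ for every $j$, since otherwise $v_{n-1}\approx0$. If $c_1$ is small, the projection of $\Phi^\tau(\Xc_j)$ to $M$ has diameter at most $3\ell+O(re^{C\tau}+\tau/K)\leq4\ell$. So, once $\Xc_0$ is lifted to the universal cover, there is a unique lift of each $\Xc_{j+1}$ which meets the image of the lift of $\Xc_j$.

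Let $o$ be the point on the axis of $\Xc_0$ at distance $1$ behind it, and let $\rho$ be the distance from $o$. If $\alpha$ is the angle between a unit speed geodesic and $\nabla\rho$, the Hessian comparison theorem gives $(\cos\alpha)'\geq c\sin^2\alpha$. Thus $\sin\alpha$ decays exponentially once $\alpha\leq\pi/3$. We have $\alpha=O(r)$ on $\Xc_0$. Moreover,
\[
\sup_{\Xc_{j+1}}\alpha\lesssim e^{-c\tau}\sup_{\Xc_j}\alpha+r .
\]
Hence $\alpha=O(r)$ on all the lifted boxes.

On a ball of radius $20\ell$ about the projection of $\Xc_j$, choose orthonormal vector fields $X_1,\dots,X_{d-1}$ orthogonal to $\nabla\rho$, and project them to $M$. By Lemma \ref{dist}, we can take them with bounded first derivatives and with $C^{k_1}$ norms $O(K^C)$. Let $y^{j}=(\xi(X_1),\dots,\xi(X_{d-1}))$, so that $|y^j|=|\xi|_g\sin\alpha$. We make $y^j$ into a symbol by a cutoff equal to $1$ near $\Ec$ above the ball of radius $10\ell$.

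\paragraph{Step 2: Smoothness along spheres.}
Near $\Xc_j$, the functions $(x,|\xi|_g,y^j)$ are coordinates, and $|y^{j+1}\circ\Phi^\tau|\leq e^{-c\tau}|y^j|$ by Step 1. Taylor's formula in $y^j$ gives, in an $r$-neighborhood of $\Xc_j$,
\[
y^{j+1}\circ\Phi^\tau=\mathsf m_j\,y^j,\qquad|\mathsf m_j|\leq e^{-c\tau}+O(rK^Ce^{C\tau})\leq2e^{-c\tau},
\]
if $c_1$ is small. Here $\mathsf m_j$ is a tame matrix, which we cut off to that neighborhood. By Proposition \ref{calc},
\[
\Op(y^{j+1})v_{j+1}\approx\Op(a_{j+1})U(\tau)\Op(\mathsf m_j)\Op(y^j)v_j .
\]
Therefore
\[
\|\Op(y^{j+1})v_{j+1}\|\lesssim e^{-c\tau}\|\Op(y^j)v_j\|+hr^{-C}.
\]
Since $e^{-c\tau}=h^{cc_1\beta}$, after a number $n_1$ of steps depending on $\beta$, the vector $v=v_{n_1}$ satisfies $\Op(y^{n_1})v\approx0$. By Proposition \ref{calc}(i),
\begin{equation}\label{smooth}
\|X_1v\|_{L^2(B)}\lesssim r^{-C_1},\qquad\int|y^{n_1}|^2d\mu_v\approx0 .
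\end{equation}
Here $B$ is the ball of radius $10\ell$ attached to $\Xc_{n_1}$, and $C_1$ does not depend on $\beta$.

\paragraph{Step 3: Escape from the boxes.}
Let $n_2$ be an integer independent of $\beta$, and put $n=n_1+n_2+1$. Then
\[
v_{n-1}\approx U(n_2\tau)\Op(b)v,\qquad b=\zeta\prod_{j=1}^{n_2}a_{n_1+j}\circ\Phi^{j\tau},
\]
where $\zeta$ is a tame cutoff equal to $1$ on $\Xc_{n_1}$ and supported in its $r$-neighborhood. By \eqref{wick}, it suffices to bound $\mu_v(\mathrm{supp}\,b)$.

Let $C_2$ be large in terms of $n_2$. By \eqref{smooth}, the part of $\mathrm{supp}\,b$ where $|y^{n_1}|>r^{C_2}$ has measure $O(hr^{-C})$. Let $(x,\xi)$ belong to the other part. The ray from $o$ through $x$ then stays within distance $1$ of the trajectory of $(x,\xi)$ up to time $n_2\tau$. So it passes within $O(1)$ of the lift of $\Xc_{n-1}$. In negative curvature, rays from $o$ diverge exponentially. Hence $x$ lies within distance $\lambda=Ce^{-cn_2\tau}$ of one fixed ray.

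The field $X_1$ is orthogonal to this ray. The one-dimensional Sobolev inequality along its integral curves shows that the mass of $v$ in the $2\lambda$-neighborhood of the ray, near $\Xc_{n_1}$, is
\[
\lesssim\lambda\|v\|\big(\|v\|+\|X_1v\|_{L^2(B)}\big)\lesssim\lambda r^{-C_1}.
\]
By Proposition \ref{calc}(i), we get $\mu_v(\mathrm{supp}\,b)\lesssim\lambda r^{-C_1}+hr^{-C}$. We choose first $n_2$ so that $\lambda r^{-C_1}\leq r^2$, and then $\beta$ small.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

Fix $\beta$, $\tau$ and $n$ as in Lemma \ref{hyp}. Let $f\in\Omega_{2R}^-$, and consider the symbols $a_j$ of Proposition \ref{main}. By Lemma \ref{rich}, the set where $|a_j|>h$ is covered by $N_*=O(K\eta^{-4\cdot3^n})$ boxes. Choose $\beta'$ so small that $N_*^n\leq r^{-1/2}$. With a partition of unity, write $a_j$ as a sum of $N_*$ tame symbols supported in boxes, plus a symbol bounded by $h$. Expanding the product in \eqref{confine} and using Lemma \ref{hyp}, we bound it by $O(r^{1/2})$. Hence, for fixed localized $u,u'$ and $K\leq t\leq\eta^{-1/10}$,
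\begin{equation}\label{allstates}
|\scal{U_{W_\theta}(t)u,u'}|\lesssim\eta^{1/10}
\end{equation}
outside an event of $\theta$-probability $\exp(-\eta^{-1/10})$.

Cover $M$ by finitely many balls of radius $\rho_0/2$. Let $D_0,D_0'$ be two of them, and let $D,D'$ be their doubles. The function $W_\theta$ vanishes on all trajectories of duration $t_0$ which end near $D_0$. By \eqref{model} and Proposition \ref{calc}, for moderate $\theta$,
\[
\|1_{D_0}(S_{f-hW_\theta}-S_f)\|_{L^2\to L^\infty(J,L^2)}\leq h^{1/2}.
\]
Both operators satisfy \eqref{short} at a sharp pair whose time exponent is smaller than $p$. Interpolation gives $c=c(d)>0$ such that
\begin{equation}\label{stable}
\|1_{D_0}(S_{f-hW_\theta}-S_f)\|_{L^2\to L^p(J\times M)}\lesssim h^{-1/p+c}.
\end{equation}
The same holds for $D_0'$.

Put $\epsilon=\eta^{1/(20C_*)}$. We may assume that $\epsilon\geq h^c+\eta^{1/10}$. Consider the vectors $h^{1/p}S_f^*G$, where $\|G\|_{L^{p'}}\leq1$ and $G$ is supported in $J\times D_0$. They are localized. Choose an $\epsilon$-net among them by Lemma \ref{entropy}, and do the same for $D_0'$. The two nets give at most $\exp(2\eta^{-1/20})$ pairs. So \eqref{allstates} holds for all these pairs outside an event of probability $\exp(-\frac12\eta^{-1/10})$.

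Recall that $\scal{\Kc_tG,G'}=\scal{U(t)S^*G,S^*G'}$. Outside that event, for moderate $\theta$, the estimates \eqref{model} and \eqref{stable} show that the operator $\Kc_t$ associated with $f-hW_\theta$ satisfies
\begin{equation}\label{block}
\|1_{D_0'}\Kc_t1_{D_0}\|_{L^{p'}\to L^p}\leq C\epsilon h^{-2/p}.
\end{equation}
By Lemma \ref{transfer}, the set of $f\in\Omega_R^-$ for which \eqref{block} fails has probability $O(\exp(-\frac14\eta^{-1/10}))$. We sum over the balls, over $t\in t_0\Z\cap[K,\eta^{-1/10}]$ and over dyadic $h$. By the Borel--Cantelli lemma, \eqref{noreturn} holds almost surely on $\Omega_R^-$ for the pair $(p,p)$, with $T_0=K$ and some $\delta>0$.

Any other sharp pair with time exponent in $(2,\infty)$ lies strictly between $(p,p)$ and another sharp pair. Interpolation with \eqref{short} gives \eqref{noreturn} for it, with a smaller $\delta$. We apply Proposition \ref{reduc} and absorb $K^{1/2}$ in the power gain. The non-sharp pairs are covered by Theorem \ref{thm1}. \hfill$\Box$

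\section{Nonlinear applications}

We return to the operator $\Delta_g$ on $L^2(M,d\mathrm{vol}_g)$. For dyadic $L\geq1$, let $u_L$ be the Littlewood--Paley piece of $u$ at frequency $L$. Let $\Rc$ stand for either the identity or $\nabla\scal{\Lambda_g}^{-1}$.

Theorem \ref{thm3} follows from a bilinear estimate. Without the gain $\delta$, estimates of this type hold on every compact three-manifold; see \cite{Hani}.

\begin{lem}\label{bil}
Let $d=3$. There is $\delta=\delta(s)>0$ such that almost surely, for $u=e^{it\Delta_g}u_0$ and $w=e^{it\Delta_g}w_0$,
\[
\|u_L\,\Rc w\|_{L^2([0,1]\times M)}\lesssim L^{1-\delta}\|u_0\|\|w_0\| .
\]
\end{lem}

\begin{proof}
Normalize $\|u_0\|=\|w_0\|=1$. The pair $(4,4)$ is non-sharp. By Theorem \ref{thm1} and Bernstein's inequalities, there is $\delta_1\in(0,1/4)$ such that
\[
\|u_L\|_{L^4_{t,x}}\lesssim L^{1/2-\delta_1},\qquad\|\Rc w_N\|_{L^4_{t,x}}\lesssim N^{1/2-\delta_1}.
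\]
So the frequencies $N\leq L^{1+\delta_1}$ of $w$ contribute $O(L^{1-\delta_1})$. We may now assume that $w$ has frequencies $\gtrsim L^{1+\delta_1}$ and that $L$ is large.

Let $B$ be a ball of radius $1/L$ with center $x_0$. Let $v$ be a unit vector whose spectrum for $-\Delta_g$ lies in $[\lambda^2,\lambda^2+L^2]$, where $\lambda\gtrsim L^{1+\delta_1}$. In coordinates, put $\phi=\zeta\sqrt{|x-x_0|^2+L^{-2}}$, with $\zeta$ a cutoff at unit scale. Then
\[
|\nabla\phi|\lesssim1,\qquad\nabla^2\phi\geq(cL1_{2B}-C)g,\qquad|\nabla^2\phi|\lesssim L,\qquad|\nabla^3\phi|\lesssim L^2 .
\]
Pair $(\Delta_g+\lambda^2)v$ with $\nabla\phi\cdot\nabla v+\frac12(\Delta_g\phi)v$, take real parts and integrate by parts. This gives $L\|\nabla v\|_{L^2(2B)}^2\lesssim\lambda^2+\lambda L^2$. Pairing instead with $v$ times the square of a cutoff to $2B$ gives $\lambda^2\|v\|^2_{L^2(B)}\lesssim\|\nabla v\|_{L^2(2B)}^2+L^2$. Hence
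\[
\|\Rc v\|_{L^2(B)}^2\lesssim L^{-1}+L/\lambda\lesssim L^{-\delta_1}.
\]

Let $I'$ be a time interval of length $L^{-2}$. Spectral windows of length $L^2$ are almost orthogonal in time on $I'$. Therefore the numbers $m_B=\int_{I'}\|\Rc w\|^2_{L^2(B)}dt$ satisfy $m_B\lesssim|I'|L^{-\delta_1}$. For a covering of $M$ by such balls with bounded overlap, we also have $\sum_Bm_B\lesssim|I'|$. Thus $\|m_B\|_{\ell^{3/2}}\lesssim|I'|L^{-\delta_1/3}$. By Sobolev's inequality on $I'$ and on $B$, and by Bernstein's inequalities,
\[
\Big(\sum_B\sup_{I'\times B}|u_L|^6\Big)^{1/3}\lesssim\frac L{|I'|}\int_{I'}\big(\|u_L\|_{L^6}^2+\|L^{-2}\partial_tu_L\|_{L^6}^2\big)dt .
\]
We use H\"older's inequality in $B$, sum over $I'$, and apply \eqref{str} with the exponent \eqref{loss} at the endpoint $(2,6)$. This gives $\|u_L\Rc w\|_{L^2_{t,x}}^2\lesssim L^{1-\delta_1/3}\cdot L$.
\end{proof}

\paragraph{Proof of Theorem \ref{thm3}.}
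We use the norms $\|u\|_{X^{\gamma,b}}=\|e^{-it\Delta_g}u\|_{H^b(\R,H^\gamma)}$, as in \cite{BGT2}. For $b>1/2$, elements of $X^{0,b}$ are integrable superpositions of modulated free solutions, so Lemma \ref{bil} extends to them. By Bernstein's inequalities we also have $\|u_L\Rc w\|_{L^2_{t,x}}\lesssim L^{3/2}\|u_L\|_{X^{0,b}}\|w\|_{X^{0,0}}$. Interpolating in $w$, we find $b'\in(0,1/2)$ such that, for all $b>1/2$,
\[
\|u_L\Rc w\|_{L^2([0,1]\times M)}\lesssim L^{-\delta/2}\|u\|_{X^{1,b}}\|w\|_{X^{0,b'}} .
\]
Fix $b\in(1/2,1-b')$. Let $\nu_0=3+\delta$ and $\epsilon=(\nu-3)/2<\delta/2$. Since $|u_L|\lesssim L^{1/2}\|u\|_{H^1}$, H\"older's inequality gives
\[
|u|^{1+\epsilon}\lesssim\sum_LL^{\epsilon/2}|u_L|^{1+\epsilon}\lesssim\|u\|_{H^1}^\epsilon\sum_LL^\epsilon|u_L| .
\]
Summing over $L$ and using the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{key}
\int_0^1\!\!\int_M|u|^{\nu-1}|\Rc w_1||\Rc w_2|\lesssim\|u\|_{X^{1,b}}^{\nu-1}\|w_1\|_{X^{0,b'}}\|w_2\|_{X^{0,b'}} .
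\end{equation}

Let $F(u)=|u|^{\nu-1}u$. Then $|F(u)-F(v)|\lesssim(|u|+|v|)^{\nu-1}|u-v|$ and
\[
|\nabla(F(u)-F(v))|\lesssim|u|^{\nu-1}|\nabla(u-v)|+(|u|+|v|)^{\nu-2}|u-v||\nabla v| .
\]
We estimate the $X^{1,-b'}$ norm by duality, using
\[
\scal{F,\scal{\Lambda_g}w}=\scal{F,\scal{\Lambda_g}^{-1}w}+\scal{\nabla F,\nabla\scal{\Lambda_g}^{-1}w}.
\]
Each resulting term is bounded by \eqref{key}. For the term containing $|u-v||\nabla v|$, we first apply H\"older's inequality with respect to the measure $|\nabla v||\Rc w|\,dx\,dt$. This gives, for the norms restricted to $[0,T]$ with $T\leq1$,
\[
\|F(u)-F(v)\|_{X^{1,-b'}}\lesssim(\|u\|_{X^{1,b}}+\|v\|_{X^{1,b}})^{\nu-1}\|u-v\|_{X^{1,b}} .
\]

The Duhamel operator maps $X^{1,-b'}$ to $X^{1,b}$ on $[0,T]$ with norm $O(T^{1-b-b'})$; see \cite{BGT2}. The contraction principle gives existence, uniqueness and Lipschitz dependence for a time depending only on $\|u_0\|_{H^1}$. The same contraction applies to the Galerkin approximations, which therefore converge in $C([0,T],H^1)$. They conserve the mass and the energy
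\[
\int_M\Big(\frac12|\nabla u|^2+\frac1{\nu+1}|u|^{\nu+1}\Big)d\mathrm{vol}_g,
\]
and hence so does $u$. The $H^1$ norm stays bounded, and the local result can be iterated in both time directions. \hfill$\Box$

\paragraph{Proof of Theorem \ref{thm4}.}
For $p\geq4$, interpolate Proposition \ref{longdisp} with \eqref{short} at $(3p/4,\infty)$. This gives \eqref{noreturn} for $(p,\infty)$, with $T_0=3$ and gain $\delta_0/4$. Put $\delta=\min(\delta_0/4,\sigma-1)$. By Proposition \ref{reduc},
\[
\|e^{it\Lambda_g^\sigma}u_0\|_{L^p([0,1],L^\infty)}\lesssim\|u_0\|_{H^\gamma},\qquad\gamma>\frac d2-\frac{1+\delta}p .
\]
Choose $p>\nu-1$ satisfying this condition, and let $Y_T=C([0,T],H^\gamma)\cap L^p([0,T],L^\infty)$. By Minkowski's inequality, the Duhamel operator maps $L^1([0,T],H^\gamma)$ to $Y_T$. For $\gamma\leq d$, the Sobolev spaces of $g$ and $g_0$ coincide. The product rule in $H^\gamma\cap L^\infty$ then gives
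\[
\|F(u)-F(v)\|_{L^1([0,T],H^\gamma)}\lesssim T^{1-\frac{\nu-1}p}(\|u\|_{Y_T}+\|v\|_{Y_T})^{\nu-1}\|u-v\|_{Y_T}.
\]
As in \cite{BGT,Dinh}, the contraction principle gives a unique solution in $Y_T$, with $T$ depending only on $\|u_0\|_{H^\gamma}$, and Lipschitz dependence on the data. \hfill$\Box$

\appendix
\section{Two auxiliary lemmas}

The first lemma is a concentration inequality of the type considered in \cite{Chatterjee}. What matters for us is that it involves only the $\ell^1$ norm of the gradient.

\begin{lem}\label{stein}
Let $\theta$ be a standard Gaussian vector in $\R^N$, and let $F=\sum_{b=1}^NF_b$ be a complex $C^1$ function of $\theta$. Suppose that everywhere
\[
|F|\leq2,\qquad|F_b|\leq B,\qquad\sum_b|\partial_bF|\leq L .
\]
Suppose also that, outside an event of probability $\epsilon$,
\[
\max_b|F_b|\leq\alpha,\qquad\sum_b|\E_bF_b|\leq\alpha' .
\]
Then, for every integer $m\geq1$,
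\[
\|F\|_{L^{2m}}^2\leq8m\alpha L+4\alpha'+4(4NB\epsilon)^{1/m}.
\]
\end{lem}

\begin{proof}
Put $G=F^{m-1}\overline F{}^m$. Then
\[
\E|F|^{2m}=\sum_b\E[F_b(G-\E_bG)]+\sum_b\E[(\E_bF_b)G].
\]
The exceptional event contributes at most $2NB\epsilon4^m$. On its complement we use the bounds $\alpha$ and $\alpha'$. The one-dimensional Gaussian Poincar\'e inequality in $L^1$ gives $\E|G-\E_bG|\leq2\E|\partial_bG|$, and $\sum_b|\partial_bG|\leq2mL|F|^{2m-2}$. So $x=\|F\|_{L^{2m}}$ satisfies
\[
x^{2m}\leq(4m\alpha L+2\alpha')x^{2m-2}+2NB\epsilon4^m .
\]
One of the two terms on the right is at least $x^{2m}/2$, and the result follows.
\end{proof}

\begin{lem}\label{dist}
Let $f\in\Omega_{2R}^-$, and let $\rho$ be the distance from a point of the universal cover. Where $\rho\geq1/4$, we have $|\nabla^2\rho|\lesssim1$ and $|\nabla^j\rho|\lesssim(1+\rho)^{C}$ for $j\leq k_1+1$.
\end{lem}

\begin{proof}
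The Hessian comparison theorem gives $0\leq\nabla^2\rho\lesssim g$. Let $T_j=\nabla^j\rho$ with $j\geq3$. Differentiate $|\nabla\rho|^2=1$ $j$ times and commute the derivatives. This gives
\[
\nabla_{\nabla\rho}T_j+\sum_{i=1}^j(\nabla^2\rho)_iT_j=E_j .
\]
Here $(\nabla^2\rho)_i$ acts on the $i$-th index, and $E_j$ is a polynomial in $T_1,\dots,T_{j-1}$ and in derivatives of the curvature. The operators $(\nabla^2\rho)_i$ are nonnegative, so $\frac d{d\rho}|T_j|\leq|E_j|$ along each ray. The values at $\rho=1/4$ are bounded in terms of $R$. The result follows by induction on $j$.
\end{proof}

\end{document}
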